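\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\def\C{\mathbb C}\def\R{\mathbb R}\def\Z{\mathbb Z}
\def\cP{\mathcal P}\def\cC{\mathcal C}
\def\sX{\mathsf X}\def\sW{\mathsf W}\def\sY{\mathsf Y}
\def\eps{\varepsilon}
\DeclareMathOperator{\Lk}{Lk}
\DeclareMathOperator{\re}{Re}

\title[Hierarchical hyperbolicity of complex braid groups]{Complex braid groups and Artin groups of hyperbolic type are hierarchically hyperbolic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\bf Abstract.}
We prove that the braid group of every finite complex reflection group is a hierarchically hyperbolic group, and that so is the Artin group of every word hyperbolic Coxeter group. This covers all Artin groups of spherical type. The hierarchy is built from the irreducible parabolic subgroups, for which we construct analogues of subsurface projections and of twisting numbers. It follows that an irreducible complex braid group of rank at least $3$, taken modulo its center, acts acylindrically on its curve graph and has a Nielsen--Thurston classification. It also follows that Artin groups of hyperbolic type have a solvable conjugacy problem, satisfy a quadratic isoperimetric inequality, and satisfy the Tits alternative.

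\tableofcontents

\section{Introduction}

Let $W$ be a finite complex reflection group and $B$ its braid group \cite{BMR}. Extending the work of Cumplido, Gebhardt, Gonz\'alez-Meneses and Wiest on Artin groups of spherical type \cite{CGGW}, Gonz\'alez-Meneses and Marin \cite{GM} defined the parabolic subgroups of $B$. They showed that the irreducible ones behave like the simple closed curves of a punctured disc, and organized them into a \emph{curve graph}.

For mapping class groups, curves control the whole large scale geometry. By the work of Masur and Minsky \cite{MM}, the word metric can be recovered from the projections to the curve graphs of all subsurfaces, annuli included. Behrstock, Hagen and Sisto axiomatized this structure under the name of \emph{hierarchically hyperbolic group} \cite{BHS1,BHS2}. Whether the parabolic subgroups of an Artin group of spherical type give rise to such a structure is the question which motivates the work of Calvez and Wiest \cite{CW}; see also the marking graph of Ragosta \cite{Rag}. Hierarchical hyperbolicity is known for the Artin groups which come from mapping class groups, such as those of types $A_n$ and $B_n$ (see \cite{CC}), for right-angled Artin groups \cite{BHS1}, and, by Hagen, Martin and Sisto \cite{HMS}, for Artin groups which are both of large and of hyperbolic type. Here \emph{hyperbolic type} means that the Coxeter group is word hyperbolic, which includes the spherical case.

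Our main result answers this question, for all complex braid groups, and removes the large type assumption from the theorem of \cite{HMS}.

\begin{theorem}\label{main}
Let $G$ be the braid group of a finite complex reflection group, or a finitely generated Artin group of hyperbolic type. Then $G$ is a hierarchically hyperbolic group.
\end{theorem}

The unbounded domains are of two kinds. Each irreducible parabolic subgroup $P$ of spherical type provides a quasi-line, along which the center of $P$ translates. It plays the part of an annulus. The other domains are attached to pairs $D\subsetneq Q$, where $D$ is parabolic and $Q$ is irreducible parabolic or equal to $G$. They play the part of discs with holes.

Let $\Gamma$ be the curve graph of an irreducible $B$. Its vertices are the proper irreducible parabolic subgroups. Two of them are joined if they are nested, or if they commute and intersect trivially.

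\begin{theorem}\label{main2}
Let $B$ be an irreducible complex braid group of rank at least $3$. Then $B/Z(B)$ is a hierarchically hyperbolic group whose top level hyperbolic space is equivariantly quasi-isometric to $\Gamma$. It acts acylindrically on $\Gamma$. Each of its elements has finite order, or has a nontrivial power fixing a vertex of $\Gamma$, or is loxodromic on $\Gamma$.
\end{theorem}

The general theory now applies, with the following consequences among others \cite{BHS2,BHS3,DHS,HHP}.

\begin{corollary}
Let $G$ be as in Theorem \ref{main}. Its word metric satisfies a Masur--Minsky distance formula. It is semihyperbolic, so it satisfies a quadratic isoperimetric inequality and has a solvable conjugacy problem. It has finite asymptotic dimension. Each of its subgroups is virtually abelian or contains a nonabelian free group.
\end{corollary}

The paper is organized as follows. Sections 2 and 3 provide the geometric input, which comes from the metrics of Couwenberg, Heckman and Looijenga \cite{CHL} (Thurston's \cite{Thu} in type $A$). In Section 2 we show that the completed universal covers of their flat cones are CAT(0). In Section 3 we deduce that each irreducible parabolic subgroup, and $G$ itself, acts on a CAT($-1$) complex whose stabilizers are essentially the smaller parabolic subgroups. The rest of the paper is group theory. In Section 4 we construct the projections, and in Section 5 the twisting numbers, which are quasimorphisms. In Section 6 we assemble them by means of the criterion of Behrstock, Hagen, Martin and Sisto \cite{BHMS}. Theorem \ref{main2} is proved in Section 7.

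We close with some comments on the origin of the methods. For the undeformed metric and a real $W$, Theorem \ref{cat0} is the statement conjectured by Allcock \cite{All}; see \cite{PP1} for low ranks. We need it along the whole deformation, and we prove it in full. The proof rests on Bowditch's theory of short loops \cite{Bow}. Following a short loop along a deformation, of a different kind, is also proposed by Panov and Petrunin \cite{PP2}. Blowing up the vertices of a commutation graph to quasi-lines given by quasimorphisms is the strategy of \cite{HMS,HRSS}, and the graded constants of Section 6 are modelled on \cite{HMaS}. The classification of reflection groups only enters through the results we quote. Our arguments do not reach the Artin groups whose Coxeter group contains $\Z^2$.

\section{Dunkl cones}

In this section we study a one-parameter family of flat K\"ahler cone metrics on the hyperplane complement. We show that their unit spheres shrink monotonically to a point, and we deduce an upper curvature bound for their universal covers.

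\subsection{The metrics}

Let $W<U(V)$ be an irreducible reflection group of rank $n\geq1$, with set of mirrors $\mathcal A$ and hyperplane complement $X$. Hermitian forms are linear in the first variable. For $H\in\mathcal A$ let $n_H$ be a unit normal vector and $\alpha_H=\langle\cdot,n_H\rangle$. By Schur's lemma,
$$\sum_H\alpha_H(u)n_H=cu,\qquad c=|\mathcal A|/n.$$
Let $W_i<U(V_i)$ be an irreducible factor of a proper parabolic subgroup. Its constant satisfies $c_i<c$, because equality would force all the other $n_H$ to be orthogonal to $V_i$. In particular $c>1$ if $n\geq2$.

For $z\in X$ and $k\geq0$ put
$$u*v=\sum_H\frac{\alpha_H(u)\alpha_H(v)}{\alpha_H(z)}\,n_H,\qquad \nabla^k_uv=d_uv-k\,u*v,\qquad a=a(k)=1-kc,\qquad k_0=1/c.$$
The Euler field $E(z)=z$ satisfies $E*u=cu$ and $\nabla^k_uE=au$.

\begin{theorem}[{\cite[\S\S2--3]{CHL}}]
The connections $\nabla^k$ are flat and torsion free. If $n\geq2$, there is a family $h_k$, $0\leq k\leq k_0+\eps$, of $W$-invariant $\nabla^k$-parallel Hermitian forms on $TX$, real analytic in $k$, with $h_0=\langle\cdot,\cdot\rangle$. The form $h_k$ is positive definite for $k<k_0$, and $h_{k_0}$ is positive semidefinite with kernel $\C E$.
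\end{theorem}

For $n=1$ we take $h_k=|z|^{-2k}|dz|^2$. We often omit the index $k$. For $k\neq k_0$ set $e=E/a$ and $\Phi=h(e,e)$. Then $\nabla e=\mathrm{Id}$, so $e$ is the position vector in affine charts. We have $\Phi(\lambda z)=|\lambda|^{2a}\Phi(z)$ and, for a constant vector $u$,
\begin{equation}\label{derivs}
\partial_u\Phi=h(u,e),\qquad \partial_u\bar\partial_u\Phi=h(u,u),\qquad \partial_u^2\Phi=-k\,h(u*u,e).
\end{equation}

\subsection{Local structure}

Let $n\geq2$ and $x\in V\setminus\{0\}$. Write its stabilizer as a product $W_x=W_1\times\dots\times W_r$ of irreducible factors, and $V=L\oplus V_1\oplus\dots\oplus V_r$ accordingly. Objects attached to $W_i$ carry an index $i$. We decrease $\eps$ so that $(k_0+\eps)c_i<1$ for all $x$ and $i$. For a fixed $k<k_0$, the next lemma is due to de Borbon and Panov \cite{dBP}. We need it with parameters.

\begin{lemma}\label{local}
There are $W_x$-equivariant holomorphic coordinates $w=(w_L,w_1,\dots,w_r)$ centered at $x$, analytic in $k\in[0,k_0+\eps]$ and defined on a fixed neighborhood of $x$, in which $\nabla^k$ is the product $\nabla^x$ of the trivial connection on $L$ and the connections of the $W_i$. In these coordinates
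$$h_k=h^L_k\oplus\bigoplus_i\lambda_i(k)h^i_k,\qquad E=x+a\Big(w_L+\sum_ie_i\Big),$$
where $h^L_k$ is a constant form on $L$.
\end{lemma}

\begin{proof}
Put $y=z-x$ and let $R$ be the endomorphism equal to $0$ on $L$ and to $c_i$ on $V_i$. In the coordinate $y$ we have $\nabla=\nabla^x-k\Omega$, where $\Omega$ is holomorphic near $0$. The eigenvalues of $k\,\mathrm{ad}R$ lie in $]-1,1[$. Hence the regular singular equation
$$d_yJ=k[R,J]-kJ\,\Omega(y),\qquad J(0)=\mathrm{Id},$$
in which $d_y$ is the derivative along the radial field, has a unique holomorphic solution. The equation says that the $1$-form $\Theta=\nabla^x-J\nabla J^{-1}$ vanishes on the radial field. As both connections are flat, the radial Lie derivative of $\Theta$ is $k[R,\Theta]$. The homogeneous components of $\Theta$ have degree at least $1$, so $\Theta=0$.

Let $\theta$ be a multivalued $\nabla^x$-parallel $1$-form, so that $\theta(ty)=\theta(y)t^{-kR}$. For $s\in[0,1]$ the form $\theta(y)J(sy)$ is parallel for a rescaling of $\nabla$, or for $\nabla^x$ if $s=0$. It is therefore closed, and radial integration gives the primitive
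$$F_s(y)=\theta(y)v_s(y),\qquad v_s(y)=\int_0^1t^{-kR}J(sty)y\,dt.$$
The time dependent field $-J(sy)^{-1}\partial_sv_s(y)$ is holomorphic, $W_x$-equivariant and independent of $\theta$, and it vanishes to second order at $0$. Its flow $\psi_s$ satisfies $F_s\circ\psi_s=F_0$. Thus $w=\psi_1^{-1}(y)$ carries $\nabla$ to $\nabla^x$.

For $k>0$, the holonomy of the loop which rotates $w_i$ once is $e^{2\pi\mathrm ikc_i}\neq1$ on $V_i$, and the identity on the other factors. So the factors are orthogonal, and the parallel field $E-a(w_L+\sum e_i)$ is a constant vector of $L$. Its value at $w=0$ is $x$. For small $k$ the holonomy on $V_i$, taken modulo $W_i$, is irreducible, so $h_k$ is a multiple of $h_k^i$ on $V_i$. These statements extend to all $k$ by analyticity.
\end{proof}

For $k\leq k_0$ the $\lambda_i$ are positive, and for $k\neq k_0$ we have
\begin{equation}\label{phi}
\Phi=h^L(x/a+w_L,\,x/a+w_L)+\sum_i\lambda_i\Phi_i(w_i).
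\end{equation}

\begin{corollary}\label{cont}
For $k<k_0$, the Riemannian distance $d_k$ of $h_k$ extends to a proper geodesic metric on $V$ inducing the usual topology. It is a cone with radius $\Phi^{1/2}$, and $d_k(p,q)$ is continuous in $(k,p,q)$.
\end{corollary}

\begin{proof}
This is clear for $n=1$. By induction and \eqref{phi}, the homogeneous function $\Phi$ is continuous and positive on $[0,k_0[\,\times(V\setminus\{0\})$. Induction and Lemma \ref{local} give the assertions about distances near each $x\neq0$. The general case follows by cutting paths into a bounded number of short pieces.
\end{proof}

\subsection{Two inequalities}

\begin{proposition}\label{key}
For $0\leq k<k_0$ and every tangent vector $u$, we have $|h(u*u,E)|\leq c\,h(u,u)$.
\end{proposition}

\begin{proof}
For $n=1$ this is an equality. By continuity we may assume that $n\geq2$, $k>0$, $u\in X$, and that the line $z+tu$ meets the mirrors at distinct points $t_H$. Put $q(t)=\Phi(z+tu)$ and $f=q_{t\bar t}$. By \eqref{derivs} we must prove
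\begin{equation}\label{goal}
|q_{tt}|\leq\frac{1-a}a\,f.
\end{equation}
The second derivatives of $q$ are $O(|t-t_H|^{-2k})$ near $t_H$, by Lemma \ref{local}, and $O(|t|^{2a-2})$ at infinity. Note that $0<a<1$ and $k+a<1$.

\emph{Step 1.} Take as origin of the line any point other than the $t_H$. On $U=\C\setminus\{0,t_H\}$ consider the flat unitary bundle whose sections are the expressions $t^{-a}Y(t)$, with $Y:U\to V$. Its connection is induced by $\nabla$, and the squared norm is $|t|^{-2a}h(Y,Y)$. This bundle has no nonzero holomorphic $L^2$ section. Indeed, $h$ is bounded below by a Euclidean form near each puncture, so $Y$ would be entire. At infinity the squared norm is comparable to $|Y|^2|t|^{-2}$, so $Y=0$.

Consequently the sections $\nabla_tv$, with $v$ smooth and compactly supported in $U$, are dense in $L^2$. Let $\eta=\eta_1dt+\eta_2d\bar t$ be a closed $L^2$ form with values in the bundle. Integration by parts gives $(\eta_1,\nabla_tv)=(\eta_2,\nabla_{\bar t}v)$ and $\|\nabla_tv\|=\|\nabla_{\bar t}v\|$. Hence $\|\eta_1\|\leq\|\eta_2\|$.

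\emph{Step 2.} In a parallel unitary frame of $TX$ over a small disc $|t|\leq r$, write $u=\sum_ju_jt^j$. On this disc, the closed form $\omega=t^{-1-a}u\,dt$ has the primitive $p=\sum_ju_jt^{j-a}/(j-a)$. Let $\chi$ be a cutoff function supported in the disc and equal to $1$ near $0$. Then $\eta=\omega-\nabla(\chi p)$ is closed and $L^2$. Step 1 and Stokes' formula on the disc give
$$0\geq\|\eta_1\|^2-\|\eta_2\|^2=\int_{|t|>r}\frac{f(t)}{|t|^{2+2a}}+\pi\sum_{j\geq0}\frac{|u_j|^2r^{2(j-a)}}{j-a}\geq\int_{|t|>r}\frac{f(t)-f(0)}{|t|^{2+2a}},$$
because $|u_0|^2=f(0)$ and the terms with $j\geq1$ are nonnegative. Let $r\to0$. The origin being arbitrary, we find that the fractional Laplacian $\mu=(-\Delta)^af$ is nonnegative away from the $t_H$.

\emph{Step 3.} Pairing the distribution $\mu$ with a bump function of radius $\delta$ at $t_H$ gives $O(\delta^{2-2a-2k})$, which tends to $0$. So $\mu$ is a positive measure. Pairing it with $\chi(t/R)$ gives a quantity which stays bounded as $R\to\infty$, since $f=O(|t|^{2a-2})$. So $\mu$ is finite.

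Let $K(t)=|t|^{2a}$. The function $K_{t\bar t}=a^2|t|^{2a-2}$ is a positive multiple of the fundamental solution of $(-\Delta)^a$. Hence $f-K_{t\bar t}\star\nu$ is killed by $(-\Delta)^a$, where $\nu$ is a positive multiple of $\mu$ and $\star$ denotes convolution. Its Fourier transform is then supported at $0$, so it is a polynomial. It lies in $L^1+L^m$ for large $m$, so it vanishes. The function $q_{tt}-K_{tt}\star\nu$ is now entire and lies in $L^1+L^m$, so it vanishes too. Since $|K_{tt}|=\frac{1-a}aK_{t\bar t}$, this proves \eqref{goal}.
\end{proof}

Near $k_0$ we have a better estimate for vectors orthogonal to $E$.

\begin{lemma}\label{end}
Let $n\geq2$.
\begin{enumerate}
\item There is $\gamma>0$ such that $a\Phi=\gamma+O(a)$ as $k\to k_0$, uniformly on the Euclidean unit sphere.
\item There is $C$ such that $|h(u*u,E)|\leq Ca\,h(u,u)$ whenever $k<k_0$ is close to $k_0$ and $h(u,E)=0$.
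\end{enumerate}
\end{lemma}

\begin{proof}
We cover the unit sphere by finitely many charts given by Lemma \ref{local}. The kernel of $h^L_{k_0}$ is $\C x$, so the linear form $\kappa=h^L(\cdot,x)/a$ is analytic in $k$. By \eqref{phi},
$$\Phi=\kappa(x)/a+2\re\kappa(w_L)+h^L(w_L,w_L)+\sum\lambda_i\Phi_i.$$
Thus $a\Phi=\gamma+O(a)$, where $\gamma=\kappa_{k_0}(x)\geq0$ is the same in overlapping charts, hence in all charts. If $\gamma=0$, then $\Phi$ has a limit at $k_0$ which is continuous on $V\setminus\{0\}$, invariant under scalars, and plurisubharmonic. This limit is constant by the maximum principle. But its complex Hessian is $h_{k_0}\neq0$. This proves (1).

For (2), we use the norm $\|v\|^2=|v_L|^2+\sum h^i(v_i,v_i)$ in the chart. We have
$$h(v,E)=a\Big(\kappa(v_L)+h^L(v_L,w_L)+\sum\lambda_ih^i(v_i,e_i)\Big)=O(a\|v\|).$$
If $h(u,E)=0$, this formula and Cauchy--Schwarz give $|\kappa(u_L)|^2\leq Ch(u,u)$. The form $h^L+|\kappa|^2$ is uniformly positive definite by (1), so $\|u\|^2\leq Ch(u,u)$.

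Since $\nabla=\nabla^x$ in the chart, we have $u*u=\sum u_i*_iu_i+T(u,u)$, where $kT$ is the difference between the trivial connections in $z$ and in $w$. The sum contributes $O(a\|u\|^2)$ to $h(u*u,E)$, by Proposition \ref{key} for the $W_i$. It remains to bound the norm of $T$ with respect to $\|\cdot\|$.

The tensor $T$ is holomorphic and $W_x$-invariant, and its squared norm is plurisubharmonic off the mirrors. Near a generic point of a mirror $y=0$, the metric is $|y|^{-2k}|dy|^2$ plus a Euclidean one. So the only component of $T$ which could be unbounded is the one with tangential arguments and normal value. It vanishes on the mirror, by invariance, and is therefore $O(|y|^{1-k})$ in norm. Hence $\|T\|^2$ extends plurisubharmonically to the whole chart. The maximum principle, on discs with boundary in a fixed compact subset of $X$, bounds it near $x$ uniformly in $k$.
\end{proof}

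\subsection{A contracting flow}

\begin{proposition}\label{flow}
Let $n\geq2$. There is a smooth family of diffeomorphisms $\phi_k$ of $X$, $0\leq k<k_0$, with $\phi_0=\mathrm{id}$ and $\Phi_k\circ\phi_k=\Phi_0$, such that $\tilde h_k=\phi_k^*h_k$ satisfies
$$\frac{a(l)^2}{a(k)^2}\,\tilde h_k\leq\tilde h_l\leq\tilde h_k\quad(k\leq l),\qquad\text{and}\qquad\tilde h_k\leq Ca(k)h_0\ \text{ on the unit sphere.}$$
Moreover, for $k>0$ the origin is not an interior point of any geodesic of $(V,d_k)$.
\end{proposition}

\begin{proof}
The last assertion also holds for $n=1$, and we may assume it in ranks smaller than $n$.

Write $\dot h=\partial_kh=h(M\cdot,\cdot)$ and consider the time dependent field $\xi=-\frac12Me-\frac ca\,e$. It is invariant under $W$ and under scalars of modulus $1$. Differentiating $\nabla h=0$ with respect to $k$ gives
$$(\nabla_u\dot h)(v,v')=-h(u*v,v')-h(v,u*v').$$
Since $\nabla e=\mathrm{Id}$, the derivative of $h$ along the flow of $\xi$ is
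\begin{equation}\label{beta}
\beta(u,u)=\dot h(u,u)+2\re h(\nabla_u\xi,u)=\frac1a\big(\re h(u*u,E)-c\,h(u,u)\big).
\end{equation}
By Proposition \ref{key}, $-\frac{2c}ah\leq\beta\leq0$. The function $\Phi$ is constant along the flow, because $\dot\Phi=\dot h(e,e)+\frac{2c}a\Phi=-2\re h(\xi,e)$.

We show that the flow is complete. Let $p(k)$ be a trajectory, $\varrho$ its constant distance to the origin, $s$ a reflection, and $\delta(k)=d_k(p(k),sp(k))$. Suppose that $k>0$ and $\delta(k)<\varrho$. A shortest path from $p(k)$ to $sp(k)$ then avoids the origin. It also avoids the mirrors. Indeed, in a product chart each of its components is a geodesic. By induction, a component which meets the apex of $V_i$ is locally constant. So the set of times spent in a given mirror is open and closed, hence empty.

We can therefore push this path by the flow for a short time, forwards and backwards. By \eqref{beta}, the upper Dini derivatives of $\log\delta$ in both directions are at most $c/a$. As $\delta$ is continuous by Corollary \ref{cont}, $\log\min(\delta,\varrho)$ is Lipschitz as long as $k$ stays away from $k_0$. This holds for every $s$. By Corollary \ref{cont} again, $p(k)$ stays in a compact subset of $X$.

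The two-sided estimate follows by integrating the bounds on $\beta$. A vector tangent to $\{\Phi=1\}$ has the form $u=\mathrm i\lambda e+u'$, with $\lambda$ real and $h(u',e)=0$. Near $k_0$, Lemma \ref{end} gives
$$\beta(u,u)=-\tfrac{2c}a\lambda^2+\beta(u',u')\leq\big(C-\tfrac ca\big)h(u,u),$$
and the estimate on the unit sphere follows.

Finally, $\phi_k$ extends to a $1$-Lipschitz map from the round sphere onto $\{\Phi_k=1\}$. It maps the half circle $e^{\mathrm i\theta}z$, $0\leq\theta\leq\pi$, to a path of length $a\pi$. So for $k>0$ any two points of $\{\Phi_k=1\}$ are at angle less than $\pi$, which is the last assertion.
\end{proof}

\subsection{The curvature bound}

For $k<k_0$, let $Y_k(W)$ be the metric completion of the universal cover of $(X,h_k)$. It is the Euclidean cone over a complete length space $\Sigma_k$.

We use the lifting globalization theorem and the generalized Hadamard--Cartan theorem of \cite{AKP}, which need no local compactness. They concern a complete, locally CAT(1) length space $U$.
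\begin{itemize}
\item[(a)] For $p\in U$ there is a pointed complete CAT(1) length space $(\hat U,\hat p)$, with a locally distance preserving map to $(U,p)$, such that each path of length less than $\pi/2$ issuing from $p$ has a unique lift issuing from $\hat p$.
\item[(b)] If each loop of length less than $2\pi$ is null-homotopic through such loops, then $U$ is CAT(1).
\end{itemize}

\begin{theorem}\label{cat0}
For $0\leq k<k_0$, the space $Y_k(W)$ is CAT(0).
\end{theorem}

\begin{proof}
We show by induction on $n$ that $\Sigma_k$ is CAT(1), which suffices by \cite[II.3.14]{BH}. For $n=1$ it is a line.

Let $n\geq2$. The local fundamental group at $x\neq0$ injects into $\pi_1(X)$, as one sees by forgetting the mirrors which miss $x$. So by Lemma \ref{local}, away from its apex $Y_k(W)$ is locally isometric to products $L\times\prod Y_k(W_i)$. Hence $\Sigma_l$ is locally CAT(1) for each $l<k_0$. We identify all the $\Sigma_l$ by means of Proposition \ref{flow}.

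Let $\gamma$ be a loop of length $\ell<2\pi$ in $\Sigma_k$. Its length in $\Sigma_l$ is at most $\ell$ for each $l\geq k$. Call $l\in[k,k_0[$ \emph{good} if $\gamma$ extends to a continuous map of a disc to $\Sigma_l$ whose radii have lengths bounded by a constant smaller than $\pi/2$.

The loop $\gamma$ is homotopic, along short geodesics, to a piecewise smooth loop in the regular part, which is simply connected. So $\gamma$ bounds a disc with radii of bounded length. Since lengths tend uniformly to $0$ as $l\to k_0$, every $l$ close to $k_0$ is good.

Let $l$ be good. Apply (a) at the center of the disc and lift the radii. On the open ball of radius $\pi/2$, the map $\hat U\to\Sigma_l$ is a local homeomorphism, so the lifts vary continuously. Hence $\gamma$ lifts to a loop in $\hat U$. In a CAT(1) space, a loop of length at most $\ell<2\pi$ lies in a ball of radius $\ell/4$. Coning off to the center of that ball and projecting, we get a disc with radii of length at most $\ell/4$. By Proposition \ref{flow}, every $l'\in[k,l]$ with $a(l')/a(l)<2\pi/\ell$ is then good.

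After finitely many steps we find that $k$ is good. So $\gamma$ lifts to a loop of length $\ell$ in a CAT(1) space, where it contracts without getting longer. We conclude by (b).
\end{proof}

\section{Negatively curved complexes}

The goal of this section is to construct the CAT($-1$) complexes on which the rest of the paper relies, and to extract their combinatorial properties.

\subsection{Complex hyperbolic cones}

We use the following extension theorem of Allcock \cite[Theorem 3.1]{All}. Let $U$ be a complete geodesic space and $\Delta$ a nonempty closed convex subset. Then $U$ is CAT($-1$) provided that:
\begin{itemize}
\item[(A)] geodesic triangles with a vertex in $\Delta$ satisfy the CAT($-1$) inequality;
\item[(B)] local geodesics are unique in the completed tangent cone at each point of $\Delta$;
\item[(C)] for some $\lambda>0$ and all $p\notin\Delta$, the closed ball of center $p$ and radius $\lambda\,d(p,\Delta)$ is complete and CAT($-1$).
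\end{itemize}

Let $Y=\C^m\times\prod Y_k(W_i)$, and let $\rho$ be the distance to the apex. The regular part of $\{\rho<1\}$ develops into the unit ball of a Hermitian space. Pull back the complex hyperbolic metric, with curvatures in $[-4,-1]$, and let $\mathbf H(Y)$ be the completion. As a set it is $\{\rho<1\}$. Its metric and the flat one are bi-Lipschitz on $\{\rho\leq3/4\}$, with ratio $1+O(\rho^2)$.

\begin{lemma}\label{hypcone}
The space $\mathbf H(Y)$ is CAT($-1$).
\end{lemma}

\begin{proof}
We argue by induction on the sum of the ranks of the $W_i$. Let $\Delta_0$ be the unit ball of $\C^m$. The group $U(m,1)$ acts on the big ball by $(w,w')\mapsto(\gamma w,w'/j_\gamma(w))$. The function $j_\gamma$ has a logarithm, and $\C$ acts on $Y_k(W_i)$ by dilations, so these maps lift to isometries of $\mathbf H(Y)$. They are transitive on $\Delta_0$.

Near a point $p\notin\Delta_0$, Lemma \ref{local} identifies $\mathbf H(Y)$ and $\rho$ with an open subset of a simpler space $\mathbf H(Y')$ and its function $\rho$. By homogeneity of the flat cones and compactness of the unit sphere of $\bigoplus V_i$, this holds on the ball of radius $\lambda\,d(p,\Delta_0)$, for a fixed $\lambda$, whenever $\rho(p)\leq1/2$.

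Since $\mathbf H(Y)$ is complete and contractible, it now suffices to prove that $\{\rho\leq1/2\}$ is CAT($-1$). By \cite[II.1.11]{BH} we may replace it by its ultrapower $U$. We take $\Delta=\Delta_0\cap U$.

We check (A) in the ultrapower of $\mathbf H(Y)$, which is geodesic. We may assume that the vertex is the apex. In polar coordinates the metric is $dt^2+g_t$, with $g_t/\sinh^2t$ increasing in $t$, and the geodesics from the apex are the radial segments. The third side is an ultralimit of smooth paths $\gamma_j$ in the regular part, with converging lengths. In the hyperbolic cone of infinite angle, draw the curve which has the same speed and the same distance to the apex as $\gamma_j$, and has increasing polar angle. The fan joining the apex to this curve is CAT($-1$) in its length metric. Its radial map to $\mathbf H(Y)$ is $1$-Lipschitz, by the monotonicity of $g_t/\sinh^2t$. In the ultralimit, we obtain a $1$-Lipschitz map from a CAT($-1$) space which sends three paths onto the three sides and preserves their lengths. These paths must be geodesics, and (A) follows. It also follows that $U$ and $\Delta$ are convex.

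The completed tangent cones in (B) are the ultrapower of $Y$, or its half cut out by a real half-space of $\C^m$. They are CAT(0) by Theorem \ref{cat0}. Condition (C) follows from the second paragraph, since $\{\rho\leq1/2\}$ is convex in $\mathbf H(Y')$.
\end{proof}

\subsection{Parabolic subgroups}

We count the trivial group and the whole group among the parabolic subgroups of a complex braid group. We write $D\perp D'$ if the subgroups $D,D'$ commute and intersect trivially.

\begin{theorem}[\cite{GM}, and \cite{Gar} for $G_{31}$]\label{gm}
Let $B$ be an irreducible complex braid group.
\begin{enumerate}
\item Its parabolic subgroups form finitely many conjugacy classes, are stable under intersection, and form chains of bounded length.
\item A parabolic subgroup $D$ is the braid group of its image $W_D$ in $W$, and its parabolic subgroups are those of $B$ contained in $D$. It is a direct product of irreducible parabolic subgroups, its \emph{components}, and its parabolic subgroups split accordingly.
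\item The center of an irreducible parabolic subgroup $P$ has a canonical generator $z_P$, given by a path of scalars. The smallest parabolic subgroup containing a nonzero power of $z_P$ is $P$.
\item Nonzero powers of $z_P$ and $z_Q$ commute if and only if $P\subset Q$, or $Q\subset P$, or $P\perp Q$.
\end{enumerate}
\end{theorem}

A direct product of hierarchically hyperbolic groups is hierarchically hyperbolic \cite{BHS2}. So from now on $G$ is either an irreducible complex braid group (the \emph{finite case}), or the Artin group of an infinite word hyperbolic Coxeter group (the \emph{infinite case}).

In the infinite case, \emph{parabolic} will always mean conjugate to a standard parabolic subgroup of spherical type. Such a subgroup is a complex braid group \cite{vdL}. Its parabolic subgroups are those of $G$ which it contains, by \cite{BP} and \cite[Proposition 3.1]{GM}.

A \emph{curve} is a nontrivial irreducible parabolic subgroup. Two curves are \emph{compatible} if one contains the other or if they are orthogonal, and otherwise they \emph{cross}. A \emph{multicurve} is a set of pairwise compatible curves. An \emph{ambient group} is a curve or $G$. For a curve $Q$ we write $Q^\perp=C_G(Q)$. In the infinite case we put $G^\perp=1$ and $z_G=1$.

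\begin{lemma}\label{norm}
For each parabolic subgroup $D$, the group $D\,C_G(D)$ has finite index in the normalizer $N(D)$.
\end{lemma}

\begin{proof}
We have $G=\pi_1(X/W)$, where in the infinite case $X$ is the complement of the mirrors in the complexified Tits cone \cite{vdL}. The normalizer of $W_D$ acts on $V/V^{W_D}$ through a finite group, since in the infinite case it permutes the roots of $W_D$. Let $W'$ be its finite index subgroup which acts through $W_D$. The projection to $V/V^{W_D}$ induces a retraction $\varrho:\pi_1(X/W')\to D$. If $g\in N(D)\cap\pi_1(X/W')$ and $x\in D$, then $gxg^{-1}=\varrho(gxg^{-1})=\varrho(g)x\varrho(g)^{-1}$. Hence $g\in D\,C_G(D)$.
\end{proof}

\subsection{The complexes}

\begin{proposition}\label{Z}
Each ambient group $Q$ acts cocompactly and without inversions on a simplicial complex $Z_Q$, with $z_Q$ acting trivially. This complex carries an invariant complete CAT($-1$) metric, for which the cover by open stars of vertices has a Lebesgue number. Each simplex $s$ has a parabolic subgroup $D_s\subsetneq Q$, depending equivariantly on $s$, such that:
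\begin{enumerate}
\item $D_s\times\langle z_Q\rangle$ has finite index in the stabilizer of $s$, and $D_s\supset D_{s'}$ if $s$ is a face of $s'$;
\item each parabolic subgroup $D\subsetneq Q$ is some $D_s$, and if $D$ is maximal then $s$ is necessarily a vertex;
\item if $P\subsetneq Q$ is a curve and a nonzero power of $z_P$ fixes $s$, then a nonzero power of $z_P$ lies in $D_s$.
\end{enumerate}
\end{proposition}

\begin{proof}
First let $Q$ be the braid group of an irreducible $W$ of rank $n$. For $n=1$ we take a point. For $n\geq2$, fix $k$ slightly larger than $k_0$. By Lemma \ref{end} we have $\Phi<0$, so $h_k$ has signature $(n-1,1)$ and induces a complex hyperbolic metric on $\mathbb P(X)$. Let $Z_Q$ be the completion of the universal cover of $\mathbb P(X)$. This cover is the quotient of that of $X$ by the lifted scalars, so $Q$ acts on it and $z_Q$ acts trivially.

In the chart of Lemma \ref{local}, the slice $h^L(w_L,x)=0$ is transverse to $E$. It shows that $Z_Q$ is locally isometric to spaces $\mathbf H(Y)$. Here the local fundamental group injects into $\pi_1(\mathbb P(X))$, because its elements do not link the mirrors which miss $x$, whereas the scalar loop links all mirrors. Loops can be pushed into the regular part, so $Z_Q$ is simply connected. It is CAT($-1$) by Lemma \ref{hypcone} and the Cartan--Hadamard theorem.

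Lift a $W$-invariant triangulation of $\mathbb P(V)$ in which the mirrors are subcomplexes, and subdivide barycentrically. The Lebesgue number exists by compactness of $\mathbb P(V)$. Let $D_s$ be the local fundamental group of $X/W$ along $s$. These are the proper parabolic subgroups, by their definition in \cite{GM}, and (1) and (2) follow.

For (3), we can write $z_P^m=yz_Q^j$ with $m\neq0$ and $y\in D_s$, all three terms being pure. Some mirror belongs neither to $W_P$ nor to $W_{D_s}$. Otherwise a vector $v\neq0$ fixed by $W_P$ would satisfy $c|v|^2=\sum|\alpha_H(v)|^2\leq\max c_i\,|v|^2$, the maximum being over the factors of $W_{D_s}$. The linking number with this mirror gives $j=0$.

In the infinite case, let $Z_G$ be the modified Deligne complex \cite{CD}. It is simply connected, and is the union of the $G$-translates of a Davis chamber. Its simplex stabilizers $D_s$ are the parabolic subgroups, and they satisfy (1)--(3). Give the chamber Moussong's piecewise hyperbolic metric, for which the Davis complex is CAT($-1$) \cite{Mou}.

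At a point with stabilizer $W_T$, the link in the Davis complex is the spherical join of some space $\Lambda$ with the Coxeter sphere of $W_T$. So $\Lambda$ is CAT(1). The link in $Z_G$ is the join of $\Lambda$ with the spherical Deligne complex of $W_T$. As observed in \cite[\S7]{All}, the cone on the latter is the preimage of the real points in $\prod Y_0(W_i)$, where the $W_i$ are the factors of $W_T$, and it is convex there once this product is CAT(0). By Theorem \ref{cat0} all links are CAT(1), so $Z_G$ is CAT($-1$) by \cite[II.5.4]{BH}.
\end{proof}

We extend the action to $QQ^\perp$ by letting $Q^\perp$ act trivially. For a parabolic subgroup $D\subsetneq Q$, let $F_D\subset Z_Q$ be the subcomplex of the simplices $s$ with $D\subset D_s$. In particular $F_1=Z_Q$.

\begin{lemma}\label{F}
\begin{enumerate}
\item For a curve $P\subsetneq Q$ and $m\neq0$, $F_P$ is the fixed set of $z_P^m$. Each $F_D$ is a convex full subcomplex.
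\item If some proper parabolic subgroup of $Q$ contains a given family of parabolic subgroups $D_j$, then there is a smallest one $D$, and $\bigcap F_{D_j}=F_D$. Otherwise $\bigcap F_{D_j}=\varnothing$.
\item The $1$-skeleton of $F_D$ is quasi-isometric to $F_D$, and $F_D$ satisfies a linear combinatorial isoperimetric inequality.
\item For each $R$ there is $C$ such that the set of points within $R$ of both $F_D$ and $F_{D'}$ lies within $C$ of $F_D\cap F_{D'}$ if this is nonempty, and has diameter at most $C$ otherwise.
\end{enumerate}
\end{lemma}

\begin{proof}
For a simplex $s$ fixed by $z_P^m$, consider the smallest parabolic subgroup of $D_s$ containing a nonzero power of $z_P$. By Theorem \ref{gm} it is the same for incident simplices. The fixed set is convex, so this subgroup does not depend on $s$. It is $P$ when $D_s=P$. So the fixed set is $F_P$. In general $F_D$ is the intersection of the $F_P$ over the components of $D$, which proves (1). The same connectedness argument on $\bigcap F_{D_j}$ proves (2).

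Let $\eps_0$ be a Lebesgue number. Geodesics of $F_D$ are shadowed by edge paths of $F_D$ of comparable length, which gives the quasi-isometry. The geodesic cones over the edge loops of a given length form an equicontinuous family. So by simplicial approximation, these loops have bounded area. Together with hyperbolicity, this gives (3).

If points of $F_D$ and $F_{D'}$ are $\eps_0$-close, they lie in the open star of a common vertex, which then belongs to $F_D\cap F_{D'}$. In a CAT($-1$) space, two geodesics whose endpoints are $2R$-close are $\eps_0$-close outside a bounded neighborhood of these endpoints. Applied to a geodesic of $F_D$ and a geodesic of $F_{D'}$, this gives (4).
\end{proof}

\subsection{Multicurves}

\begin{lemma}\label{multi}
\begin{enumerate}
\item Two curves $P,T$ are compatible if nonzero powers of $z_P$ and $z_T$ commute.
\item Pairwise orthogonal curves properly contained in an ambient group $Q$ are the components of a parabolic subgroup $D\subsetneq Q$.
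\item The multicurves contained in $Q$ are finite, and form finitely many $Q$-orbits.
\item If $\sigma$ is a maximal multicurve, the commuting elements $z_P$, $P\in\sigma$, generate a subgroup of finite index of its stabilizer.
\end{enumerate}
\end{lemma}

\begin{proof}
Finitely many commuting elliptic isometries of a complete CAT(0) space have a common fixed point. So in (1) both curves lie in a parabolic subgroup, where Theorem \ref{gm} applies. In (2), any finitely many of the curves lie in some $D_s$. Distributing them among the components of $D_s$ and using induction on the rank proves (2) for finite families, and bounds their size. Then (3) follows by induction, applying (2) to the maximal members of a multicurve which are properly contained in $Q$.

For (4), let $Q\in\sigma\cup\{G\}$ and let $D$ be the product of the maximal members of $\sigma$ properly contained in $Q$. A larger proper parabolic subgroup of $Q$ would have a component which could be added to $\sigma$. So $D$ is maximal, $F_D$ is a single vertex, and $D\times\langle z_Q\rangle$ has finite index in $N_Q(D)$. We conclude by descending from $G$.
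\end{proof}

Let $\sigma$ be any multicurve, and let $Q\in\sigma\cup\{G\}$ and $D$ be as in this proof. We denote by $\cC(Q,D)$ the set of curves $T\subsetneq Q$ which are compatible with the components of $D$ and not contained in $D$. The nonempty sets $\cC(Q,D)$ are the \emph{pieces} of $\sigma$. They partition the curves outside $\sigma\cup\{G\}$ which are compatible with $\sigma$: the piece of $T$ is given by the smallest $Q$ containing it. Curves in different pieces are compatible. If $T\in\cC(Q,D)$, then $F_T\cap F_D\neq\varnothing$ in $Z_Q$, by Lemma \ref{multi}(2).

\subsection{Coarse conventions}

Fix a left invariant word metric on $G$ and a representative $D_0$ in each conjugacy class of parabolic subgroups. For $D$ conjugate to $D_0$, put
$$\cP_D=\{g\in G\ ;\ gD_0g^{-1}=D\},\qquad \cP_G=G.$$
The set $\cP_D$ is an orbit of $N(D)$ for left multiplication. For each simplex $s$ of $Z_Q$ choose, equivariantly, an orbit $\cP_s\subset\cP_Q$ of its stabilizer in $QQ^\perp$. We do so for one $Q$ in each conjugacy class, and transport these data to the others.

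We say that $g$ \emph{sees} $D$ (or $s$) if it is at bounded distance from $\cP_D$ (or $\cP_s$), and we write $\approx$ for ``at bounded distance''. In every statement, the bounds in the conclusion depend only on $G$ and on the bounds in the hypotheses. All inductions have bounded depth.

For a given bound, an element sees finitely many objects. Moreover $QQ^\perp$ has finitely many orbits on the elements which see $Q$, by Lemma \ref{norm}. So there are finitely many configurations, up to the group action, made of an element and of objects it sees. This makes the following facts uniform. The last one also uses Theorem \ref{gm}(1) in $D_s$, and Lemma \ref{multi}(3).
\begin{itemize}
\item[(S1)] If $g$ sees a simplex $s$ of $Z_Q$, it sees $Q$, the faces of $s$, and the products of components of $D_s$.
\item[(S2)] If $g$ sees $Q$ and $D\subsetneq Q$, it sees a simplex $s$ of $Z_Q$ with $D_s=D$.
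\item[(S3)] Two simplices of $Z_Q$ seen by $g$ are joined by a bounded chain of incident simplices seen by $g$.
\item[(S4)] If $D\subset D_s$, some element sees $s$ and $D$. Each multicurve is seen by some element.
\end{itemize}

\section{Projections}

In this section we fix a curve $P$, and we extend to the whole group the coordinates which are defined near $\cP_P$. This replaces surgery of curves along the boundary of a subsurface.

A \emph{gauge} for $P$ is a map $r$ from $\cP_P$ to a metric space, extended by nearest points to the elements which see $P$, such that $r(g)\approx r(g')$ in each of the following cases:
\begin{itemize}
\item $g\approx g'$;
\item $g'\in Q^\perp g$, where $Q\supsetneq P$ is a curve seen by $g$;
\item $g'\in Dg$, where $D$ is a parabolic subgroup seen by $g$, with $D\subsetneq P$ or $D\perp P$.
\end{itemize}
For example, by (S2) and (S3), we get a gauge with values in $Z_P$ by sending $g$ to a vertex that it sees.

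\begin{proposition}\label{proj}
For each gauge $r$ there is a map $\hat r$, defined on $G$ and with the same target, such that:
\begin{enumerate}
\item $\hat r(g)\approx\hat r(g')$ if $g\approx g'$, and $\hat r(g)\approx r(g)$ if $g$ sees $P$;
\item $\hat r(g)\approx\hat r(g')$ if $g$ and $g'$ see the same curve $T$ crossing $P$;
\item if $g$ sees a curve $T\subsetneq P$, then $\hat r(g)\approx r(g')$ for some $g'$ which sees $T$ and $P$.
\end{enumerate}
\end{proposition}

\begin{proof}
For each ambient group $Q\supset P$ we define, by induction, a map $r_Q$ on the elements which see $Q$. We start with $r_P=r$ and end with $\hat r=r_G$. For $Q\neq P$ we require the following.
\begin{itemize}
\item[(R1)] $r_Q(g)\approx r_Q(g')$ if $g\approx g'$, or $g'\in Q^\perp g$, or $g'\in Dg$ for a parabolic subgroup $D\subset Q$ which is seen by $g$ and does not contain $P$.
\item[(R2)] $r_Q(g)\approx r_{Q'}(g)$ if $P\subset Q'\subset Q$ and $g$ sees $Q$ and $Q'$.
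\end{itemize}
These properties give (1). Fix $Q\neq P$, and put $F=F_P\subset Z_Q$.

\emph{Step 1: the frontier.} If a simplex $s$ meets $F$, then $s\cap F$ is a face. Let $Q_s\subsetneq Q$ be the component of $D_{s\cap F}$ containing $P$. Call $s$ a \emph{frontier simplex} if moreover $s\not\subset F$.

In that case $r_{Q_s}$ is coarsely constant on $\cP_s$. Indeed, $D_s=D_1\times D_2$, where $D_1\subset Q_s$ does not contain $P$ and $D_2\perp Q_s$. The set $\cP_s$ is coarsely an orbit of $D_1D_2Q^\perp$. If $Q_s\neq P$ we apply (R1), since $D_2Q^\perp\subset Q_s^\perp$. If $Q_s=P$ we apply the definition of a gauge.

Denote this coarse value by $r(s)$. If $s\subset s'$ are frontier simplices, then $Q_{s'}\subset Q_s$, and $r(s)\approx r(s')$ by (S1) and (R2).

\emph{Step 2: bounded paths.} Let $e,e'$ be frontier edges whose ends outside $F$ are joined by a bounded edge path avoiding $F$. Then $r(e)\approx r(e')$.

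To see this, join their other ends by a bounded path in $F$, and fill the resulting loop by a simplicial map from a triangulated disc of bounded area. This is possible by Lemma \ref{F}(3). Call an edge of the disc mixed if exactly one of its ends is sent to $F$. The boundary has exactly two mixed edges, and each triangle has zero or two. So a strip of triangles leads from $e$ to $e'$ through mixed edges. Its image is a bounded chain of frontier simplices, and Step 1 applies.

\emph{Step 3: long paths.} For a vertex $v\notin F$, let $r(v)$ be the value of $r$ on the last edge of a shortest path from $v$ to $F$. Let $R_0$ be large. Then $r(v)\approx r(v')$ if $v$ and $v'$ are joined by a uniform quasi-geodesic staying at distance more than $R_0$ from $F$. Indeed, $F$ is quasiconvex in a hyperbolic graph. So the points at distance $R_0/2$ from $F$ on the two shortest paths are at a distance bounded independently of $R_0$. They can thus be joined outside $F$, and Step 2 applies.

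Step 2 also shows that $r$ changes by a bounded amount along an edge which avoids $F$ and lies within $R_0+1$ of it. Hence $r$ is coarsely Lipschitz outside $F$, and:
\begin{itemize}
\item[$(*)$] $r$ is coarsely constant on a uniform quasi-geodesic edge path which avoids $F$ and has boundedly many vertices within $R_0$ of $F$.
\end{itemize}
For any simplex $s\not\subset F$, put $r(s)=r(v)$, where $v\notin F$ is a vertex of $s$. On frontier simplices this coarsely agrees with Step 1.

\emph{Step 4: definition of $r_Q$.} Given $g$ which sees $Q$, choose a simplex $s$ seen by $g$. Put $r_Q(g)=r(s)$ if $s\not\subset F$, and $r_Q(g)=r_{Q_s}(g)$ if $s\subset F$. By the previous steps and (R2) for smaller groups, incident simplices give close values. By (S3), $r_Q$ is coarsely independent of $s$ and coarsely Lipschitz. Using (S2), we get the rest of (R1) by choosing $s$ with $D_s=1$ or $D_s=D$, and (R2) by choosing $s$ with $D_s=Q'$. This completes the induction.

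\emph{Step 5: proof of (2) and (3).} Let $T$ cross $P$ or be properly contained in $P$. Let $Q\neq P$ be an ambient group containing both, and let $g$ see $Q$ and $T$. By (S2), $r_Q(g)\approx r(v)$ for some vertex $v\in F_T\setminus F$.

If $F_T\cap F=\varnothing$, Lemma \ref{F}(4) shows that $(*)$ applies to all shortest paths of $F_T$. So $r_Q$ is coarsely constant on the elements which see $Q$ and $T$.

Otherwise, take a shortest path in $F_T$ from $v$ to $F_T\cap F$, and let $e$ be its last edge. By Lemma \ref{F}(4) and $(*)$, $r(v)\approx r(e)$. By (S4) some $g_1$ sees $e$ and $T$, and then $r_Q(g)\approx r_{Q_e}(g_1)$. The curve $T$ lies in $D_{e\cap F}$ and is not orthogonal to $P$, so $T\subset Q_e$. We may therefore start again from $(Q_e,g_1)$.

We begin this descent at $Q=G$. If $T\subsetneq P$ then $F\subset F_T$, so it only stops at $Q=P$. This proves (3). If $T$ crosses $P$, it stops at the smallest ambient group containing $T$ and $P$, by Lemma \ref{F}(2). That group does not depend on $g$, which proves (2).
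\end{proof}

\section{Twisting numbers}

In this section we construct a real valued gauge which measures twisting around a curve.

\begin{proposition}\label{twist}
For each curve $P$ there is a homogeneous quasimorphism $\varphi_P$ on $N(P)$ with $\varphi_P(z_P)=1$, which vanishes on $Q^\perp$ for each curve $Q\supsetneq P$, and on each parabolic subgroup $D$ with $D\subsetneq P$ or $D\perp P$. The family $(\varphi_P)$ can be chosen $G$-equivariant.
\end{proposition}

Recall that a homogeneous quasimorphism is a class function, is additive on commuting elements, and is determined by its restriction to a subgroup of finite index. One defined on a normal subgroup of finite index extends to the whole group if it is invariant under conjugation.

\subsection{An extension lemma}

The proof of the next lemma uses the maximizing paths of Neumann and Reeves \cite{NR}. See \cite{AMST,Tao} for related extension theorems.

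\begin{lemma}\label{ext}
Let a subgroup $H<G$ act cocompactly and without inversions on a connected simplicial complex $N$ which satisfies a linear isoperimetric inequality. Let $(\varphi_v)$ be an equivariant family of homogeneous quasimorphisms on the vertex stabilizers $H_v$, which agree on the edge stabilizers. Then the $\varphi_v$ are the restrictions of a homogeneous quasimorphism on $H$.
\end{lemma}

\begin{proof}
For each simplex $s$ choose equivariantly an $H_s$-orbit $\mathcal O_s\subset H$. For a vertex $v$ put $\tau_v(g,xg)=\varphi_v(x)$ on $\mathcal O_v$, and extend $\tau_v$ equivariantly to a bounded neighborhood by nearest points. It is a cocycle up to a bounded error. If $e$ is an edge with ends $v,v'$, then $\tau_v\approx\tau_{v'}$ near $\mathcal O_e$.

A \emph{point} is a pair $p=(v,g)$ with $g\in\mathcal O_v$. A \emph{path} from $(v_0,g_0)$ to $(v_m,g_{m+1})$ is an edge path $v_0,\dots,v_m$, together with an element $g_i\in\mathcal O_{e_i}$ for each edge $e_i=v_{i-1}v_i$. Its \emph{weight} is $w=\sum_{i=0}^m\tau_{v_i}(g_i,g_{i+1})$.

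Changing one $g_i$ changes $w$ by $O(1)$. So does an elementary homotopy of the edge path, since we may first move the $g_i$ concerned close to one another. By the isoperimetric inequality, there is $C$ such that two paths with the same ends satisfy
$$|w-w'|\leq C(m+m'+1).$$
Hence $f(p,q)=\sup(w-3Cm)$, taken over the paths from $p$ to $q$, is finite. Consider a path which realizes this supremum up to $1$. Comparing a subpath of length $m$ with a geodesic of length $m'$ between its ends gives $m\leq2m'+O(1)$. So such paths are uniform quasi-geodesics in the hyperbolic $1$-skeleton of $N$.

By concatenation, $f(p,q)\geq f(p,o)+f(o,q)-O(1)$. Equality holds up to $O(1)$ if the vertex of $o$ lies on an almost optimal path from $p$ to $q$. Moreover $f(o,o')+f(o',o)=O(1)$ if the vertices of $o$ and $o'$ are at bounded distance. Therefore $f(p,q)\approx f(p,o)+f(o,q)$ whenever the vertex of $o$ is close to a geodesic between those of $p$ and $q$.

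Taking for $o$ a center of a geodesic triangle, we see that $t(p,q)=\frac12(f(p,q)-f(q,p))$ is a cocycle up to a bounded error. It is $H$-invariant, so $x\mapsto t(p,xp)$ is a quasimorphism, whose homogenization does not depend on $p$. If $p=(v,g)$ and $x\in H_v$, then $t(p,xp)\approx\varphi_v(x)$.
\end{proof}

\subsection{A coned-off complex}

Let $Q\supsetneq P$ be an ambient group and $F=F_P\subset Z_Q$. Add to $F$ a vertex $v_T$ for each curve $T$ with $P\subsetneq T\subsetneq Q$. Add the simplices $s\cup\{v_{T_1},\dots,v_{T_j}\}$, where $T_1\subset\dots\subset T_j$ and $s$ is empty or a simplex of $F_{T_j}$. Call the result $N_Q$.

\begin{lemma}\label{coned}
The complex $N_Q$ satisfies a linear isoperimetric inequality.
\end{lemma}

\begin{proof}
Coning off uniformly quasiconvex subgraphs of a hyperbolic graph gives a hyperbolic graph \cite[Proposition 2.6]{KR}. So it suffices to show that loops of bounded length have bounded area.

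An edge $v_Tv_{T'}$ can be pushed across a triangle to pass through $F$. We may therefore assume that the loop consists of edges of $F$ and of paths $x,v_T,y$ with $x,y\in F_T$. Represent the latter by shortest paths of $F_T$. We get a polygon in $F$ with boundedly many uniformly quasi-geodesic sides.

By tree approximation, boundedly many chords of bounded length cut it into loops of bounded length and long thin quadrilaterals. The former have bounded area in $N_Q$. A quadrilateral has two bounded sides and two long sides, which lie in some $F_T$ and $F_{T'}$. By Lemma \ref{F}, its bounded sides are close to vertices $x,y$ of $F_T\cap F_{T'}=F_{T''}$. Here $T''$ is a curve, since $T$ and $T'$ both contain $P$. Up to a bounded area, the quadrilateral stands for the loop $x,v_T,y,v_{T'}$. This loop is coned off by $v_{T''}$.
\end{proof}

\subsection{Proof of Proposition \ref{twist}}

We treat the inside and the outside of $P$ separately.

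\emph{Inside.} On the stabilizer in $P$ of a vertex $v$ of $Z_P$, take the homogeneous quasimorphism which extends the exponent of $z_P$ on $D_v\times\langle z_P\rangle$. These agree on edge stabilizers. Lemma \ref{ext} gives a homogeneous quasimorphism $\chi$ on $P$ with $\chi(z_P)=1$, which vanishes on all proper parabolic subgroups.

\emph{Outside.} For an ambient group $Q\supset P$ put $C_Q=Q\cap P^\perp$. We construct by induction an $N(P)$-equivariant family of homogeneous quasimorphisms $\psi_Q$ on $C_Q$ such that:
\begin{itemize}
\item[(a)] $\psi_P(z_P)=1$, and $\psi_Q$ restricts to $\psi_T$ for each curve $T$ with $P\subset T\subset Q$;
\item[(b)] $\psi_Q$ vanishes on $Q\cap T^\perp$ for each curve $T$ with $P\subsetneq T\subset Q$, and on each parabolic subgroup $D\subset Q$ with $D\perp P$.
\end{itemize}
As $C_P=\langle z_P\rangle$, we may assume $Q\neq P$. The normalizer of $P$ in $Q$ acts cocompactly on $N_Q$, because each $D_s$ contains finitely many conjugacy classes of chains of curves. The group $P$ acts trivially, so $C_Q$ acts cocompactly by Lemma \ref{norm}. We define quasimorphisms on the vertex stabilizers in $C_Q$.

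For a vertex $v$ of $F$, write $D_v=Q_v\times D'_v$, where $Q_v$ is the component containing $P$. The stabilizer contains $C_{Q_v}\times D'_v\times\langle z_Q\rangle$ with finite index. We take $\psi_{Q_v}$ on the first factor and $0$ on the others.

By Lemma \ref{norm}, the stabilizer of $v_T$ contains $C_T\,(Q\cap T^\perp)$ with finite index. We take $\psi_T$ on the first factor and $0$ on the second. This is consistent, since the factors meet in $\langle z_T\rangle$ and $\psi_T(z_T)=0$ by (b).

In both cases the subgroup is normal and the quasimorphism is invariant, by equivariance, so it extends to the stabilizer. The edge stabilizers contain with finite index the following products of commuting subgroups:
$$\begin{array}{ll}
C_{Q_e}\cdot(D'_e\cap Q_v)\cdot(D'_e\cap D'_v)\cdot\langle z_Q\rangle&\text{for an edge }e\subset F\text{ with an end }v,\\[2pt]
C_T\cdot(Q_v\cap T^\perp)\cdot D'_v\cdot\langle z_Q\rangle&\text{for an edge }vv_T,\\[2pt]
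C_T\cdot(T'\cap T^\perp)\cdot(Q\cap T'^\perp)&\text{for an edge }v_Tv_{T'}\text{ with }T\subset T'.
\end{array}$$
By (a) and (b) for smaller groups, the quasimorphism of either end restricts to $\psi_{Q_e}$ or $\psi_T$ on the first factor, and to $0$ on the product of the others. So Lemmas \ref{ext} and \ref{coned} provide $\psi_Q$.

It satisfies (a) and the first part of (b) by construction. If $D\perp P$, then $P\times D=D_s$ for some $s$ by Lemma \ref{multi}(2), and a vertex of $s$ gives the second part of (b). By Lemma \ref{norm}, $PC_QQ^\perp$ has finite index in $N(P)\cap N(Q)$, and it acts on $C_Q$ by inner automorphisms. So we can average $\psi_Q$ over $N(P)\cap N(Q)$, which preserves (a) and (b), and transport it to the $N(P)$-conjugates of $Q$. This completes the induction.

\emph{Conclusion.} The formula $xy\mapsto\chi(x)+\psi_G(y)$ defines a homogeneous quasimorphism on $PP^\perp$, because both terms take the value $1$ on the central element $z_P$. We average it over $N(P)/PP^\perp$ and extend it to $N(P)$. We do so for one curve in each conjugacy class, and transport the result to the others. \qed

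\medskip
For $g,g'\in\cP_P$ we put $\tau_P(g,g')=\varphi_P(g'g^{-1})$. By Proposition \ref{twist}, $\tau_P(g,\cdot)$ is a gauge for $P$. If $\sigma$ is a multicurve containing $P$, then
\begin{equation}\label{dual}
\tau_P\Big(g,\ \prod_{T\in\sigma}z_T^{j_T}\,g\Big)=j_P .
\end{equation}

\section{The hierarchy}

In this section we prove Theorem \ref{main}.

\subsection{The criterion}

Let $\sX$ be a flag complex. For a set $K$ of vertices, $\Lk(K)$ is spanned by the vertices adjacent to all those of $K$. Simplices may be empty, and $\star$ now denotes the join.

Let $\sW$ be a graph whose vertices are the maximal simplices of $\sX$. The graph $\sX^{+}$ is obtained from the $1$-skeleton of $\sX$ by joining any two vertices which lie in $\sW$-adjacent simplices. For a nonmaximal simplex $\Delta$, let $\sY_\Delta$ be obtained from $\sX^+$ by deleting the vertices of all simplices with the same link as $\Delta$. Let $\cC(\Delta)\subset\sY_\Delta$ be the subgraph induced by $\Lk(\Delta)$.

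\begin{theorem}[{\cite[Theorem 1.18]{BHMS}}]\label{crit}
Assume the following, for some $\delta$.
\begin{enumerate}
\item Chains of links of simplices have bounded length.
\item Each $\cC(\Delta)$ is $\delta$-hyperbolic and $(\delta,\delta)$-quasi-isometrically embedded in $\sY_\Delta$.
\item Let $\Delta,\Sigma$ be nonmaximal simplices, and suppose that $\Lk(\Theta)\subset\Lk(\Delta)\cap\Lk(\Sigma)$ for some $\Theta$ with $\operatorname{diam}\cC(\Theta)\geq\delta$. Then there is a simplex $\Pi\supset\Sigma$ with $\Lk(\Pi)\subset\Lk(\Delta)$, such that $\Lk(\Theta)\subset\Lk(\Pi)$ for all such $\Theta$.
\item If distinct nonadjacent vertices of $\Lk(\Delta)$ lie in $\sW$-adjacent simplices, then they lie in $\sW$-adjacent simplices which contain $\Delta$.
\end{enumerate}
Let a group act on $\sX$ with finitely many orbits of links of simplices, inducing a metrically proper and cobounded action on $\sW$. Then it is a hierarchically hyperbolic group. Its domains are the links of the nonmaximal simplices, with hyperbolic spaces $\cC(\Delta)$.
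\end{theorem}

\subsection{Markings}

Our complex $\sX$ has the following vertices \emph{over} each curve $P$: an \emph{apex} $P$, and a \emph{leaf} $(P,p)$ for each $p\in\cP_P$. Each apex is joined to its leaves, and any two vertices over distinct compatible curves are joined. The \emph{support} of a set of vertices is the set of curves under them. A maximal simplex consists of a maximal multicurve with one leaf over each of its curves. It is the analogue of a marking.

The link of a simplex $\Delta$ with support $\sigma$ is the join of the following factors:
\begin{itemize}
\item the part of $\sX$ over each piece of $\sigma$;
\item the leaves over $P$, if $\Delta$ has only the apex over $P$;
\item the apex $P$, if $\Delta$ has only a leaf over $P$;
\item the cone over $G$, if $G$ is a curve and $G\notin\sigma$.
\end{itemize}
By Lemma \ref{multi}, $\sX$ has finite dimension and there are finitely many $G$-orbits of links of simplices.

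We say that $g$ sees $(P,p)$ if it sees $P$ and $\tau_P(p,g)\approx0$. Each element sees a maximal simplex. Each simplex is seen by some element, by (S4) and \eqref{dual}. Two elements which see the same maximal multicurve differ, up to bounded distance, by a product of powers of its $z_P$, by Lemma \ref{multi}(4). So by \eqref{dual}, \emph{two elements which see the same maximal simplex are at bounded distance}.

Fix a bound for which the first two statements hold. For maximal simplices $\mu,\mu'$, let $d(\mu,\mu')$ be the smallest distance between an element which sees $\mu$ and one which sees $\mu'$, with this bound.

\subsection{Intersections of links}

For a set $S$ of curves, let $S^\sharp$ be the set of curves compatible with all the members of $S$. The next lemma provides the boundary of the ``subsurface filled by $S$''.

\begin{lemma}\label{fill}
The set $\pi=S^\sharp\cap S^{\sharp\sharp}$ is a multicurve, and $S^\sharp$ is the union of $\pi$ and of some of its pieces. The set $S$ is contained in the union of $\pi$ and of the other pieces.
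\end{lemma}

\begin{proof}
The members of $S^\sharp$ and of $S^{\sharp\sharp}\supset S$ are compatible with $\pi$. A piece which misses $S^{\sharp\sharp}$ is contained in $S^\sharp$. So it suffices to show that a piece $\cC(Q,D)$ cannot meet $S^\sharp$ and $S^{\sharp\sharp}$ in two nonempty sets $\mathcal U,\mathcal U'$.

Assume it does. We claim that, for one of these two sets, the subcomplexes $F_T\cap F_D$ of $Z_Q$ have a common point. Suppose this fails for $\mathcal U$. Chains of parabolic subgroups have bounded length, so Lemma \ref{F}(2) gives two disjoint nonempty subcomplexes $F_{D_1},F_{D_2}$ which are intersections of such $F_T\cap F_D$, with $T\in\mathcal U$. The group generated by the $z_{T'}$, $T'\in\mathcal U'$, preserves both. By Lemma \ref{F}(4) it has a bounded orbit, hence a fixed point, in $F_D$. By Lemma \ref{F}(1), the claim holds for $\mathcal U'$.

By symmetry, we may thus assume that $D$ and the members of $\mathcal U$ lie in a smallest parabolic subgroup $D'\subsetneq Q$. Some component $T$ of $D'$ is not contained in $D$. It belongs to $\cC(Q,D)$ and is compatible with $\mathcal U$. For $T'\in\mathcal U'$, the element $z_{T'}$ normalizes $D'$, so one of its powers normalizes $T$ and commutes with $z_T$. Hence $T$ is compatible with $\mathcal U'$ as well. It is compatible with $\pi$ and with the other pieces, so $T\in\pi$. This is a contradiction.
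\end{proof}

\begin{corollary}\label{links}
Let $K$ be a set of vertices containing a simplex $\Sigma$. There are simplices $\Pi\supset\Sigma$ and $\Psi\subset\Pi$ such that $\Lk(K)=\Lk(\Pi)\star\Psi$. Chains of subcomplexes of the form $\Lk(K)$ have bounded length.
\end{corollary}

\begin{proof}
Apply Lemma \ref{fill} to the support $S$ of $K$. Then $\Lk(K)$ is supported in $S^\sharp$ and contains all the vertices over $S^\sharp\setminus\pi$. Over a curve of $\pi$, it contains all the leaves or none.

Let $\beta$ be a maximal multicurve in the union of the pieces outside $S^\sharp$, such that $\pi\cup\beta$ contains the support of $\Sigma$. Let $\Pi$ consist of the apex over each curve of $\pi$ whose leaves lie in $\Lk(K)$, and of an edge over each other curve of $\pi\cup\beta$. We choose these edges so that $\Sigma\subset\Pi$. Let $\Psi$ consist of the apexes over $\pi$ which lie in $\Lk(K)$. This proves the first assertion.

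Suppose that $\Lk(K')\subset\Lk(\Pi)\star\Psi$. Apply the first assertion to $K'\cup\Pi$, and put back the vertices of $\Psi\cap\Lk(K')$. This gives $\Lk(K')=\Lk(\Pi')\star\Psi'$ with $\Pi'\supset\Pi$ and $\Psi'\subset\Pi'$. So at each step of a strictly decreasing chain, either $\Pi$ grows, or it is unchanged and $\Psi$ shrinks.
\end{proof}

This gives condition (1) of Theorem \ref{crit}. It gives (3) for any $\sW$ and any $\delta\geq3$, by taking $K=\Delta\cup\Sigma$. Indeed, a link $\Lk(\Theta)\subset\Lk(K)$ which meets $\Psi$ is a cone.

\subsection{Elementary moves}

\begin{lemma}\label{gate}
Let $v,v'$ be distinct nonadjacent vertices seen by a common element, and $E=\Lk(\{v,v'\})$. There are disjoint simplices $\alpha\ni v$ and $\alpha'\ni v'$, with $E\subset\Lk(\alpha\cup\alpha')$, such that each simplex of $E$ lies in a simplex $\Sigma$ for which $\alpha\star\Sigma$ and $\alpha'\star\Sigma$ are maximal and at bounded distance.
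\end{lemma}

\begin{proof}
Let $g$ see $v$ and $v'$, and let $\Sigma$ be a maximal simplex of $E$. If $v$ and $v'$ are leaves over the same curve, we take $\alpha=\{v\}$ and $\alpha'=\{v'\}$. An element which sees $\alpha\star\Sigma$ then sees $\alpha'\star\Sigma$ too.

Otherwise they lie over crossing curves $T,T'$. Apply Lemma \ref{fill} to $S=\{T,T'\}$, so that $E$ is the part of $\sX$ over $S^\sharp$. Choose maximal multicurves $\beta\ni T$ and $\beta'\ni T'$ in the union of the pieces outside $S^\sharp$. There are finitely many orbits of triples $(g,T,T')$, so we may assume that $g$ sees $\beta$ and $\beta'$. Let $\alpha\ni v$ and $\alpha'\ni v'$ be simplices seen by $g$, with an edge over each curve of $\beta$ and of $\beta'$ respectively. Then $\alpha\star\Sigma$ and $\alpha'\star\Sigma$ are maximal.

Let $H$ be the subgroup of $G$ which fixes every curve of $\pi$ and of the pieces outside $S^\sharp$. For a piece $\cC(Q,D)\subset S^\sharp$, the group $Q\cap C_G(D)$ fixes the curves of $\pi$ and of all the other pieces. It has finitely many orbits on the multicurves of $\cC(Q,D)$, by Lemmas \ref{norm} and \ref{multi}(3), because $D$ acts trivially on them. So $H$ has finitely many orbits on the possible supports $\sigma$ of $\Sigma$. Therefore $xg$ sees $\sigma$ for some $x\in H$. The $z_U$ with $U\in\sigma$ lie in $H$, so by \eqref{dual} we can arrange that $xg$ sees $\Sigma$.

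Each $U\in\beta\cup\beta'$ crosses $T$ or $T'$. These three curves are fixed by $x$, so they are seen by both $g$ and $xg$. Proposition \ref{proj}(2) gives $\tau_U(g,xg)\approx0$. Hence $xg$ sees $\alpha\star\Sigma$ and $\alpha'\star\Sigma$. Finally, we remove from $\alpha$ and $\alpha'$ their common vertices, and add these to $\Sigma$.
\end{proof}

By Corollary \ref{links}, each subcomplex $E=\Lk(K)$ has a bounded \emph{height} in the poset of such subcomplexes, the empty one having height $0$. Let $\lambda_0<\lambda_1<\cdots$ be constants.

Let $E$ have height $j$. An \emph{$E$-move} is a pair $(\alpha,\alpha')$ of disjoint simplices with $E\subset\Lk(\alpha\cup\alpha')$, such that each simplex of $E$ lies in a simplex $\Sigma$ for which
\begin{equation}\label{edge}
\alpha\star\Sigma\text{ and }\alpha'\star\Sigma\text{ are maximal, and }d(\alpha\star\Sigma,\alpha'\star\Sigma)\leq\lambda_j.
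\end{equation}
The edges of $\sW$ are all the pairs \eqref{edge}, for all $E$ and all $E$-moves.

Taking $E=\varnothing$, we see that maximal simplices at distance at most $\lambda_0$ are adjacent. We choose $\lambda_0$ large, depending only on $G$. All edges have bounded $d$-length, so $\sW$ is equivariantly quasi-isometric to $G$. The action is thus metrically proper and cobounded. Note also that \emph{adjacent vertices of $\sX^+$ are seen by a common element}.

We choose the other constants inductively, so that condition (4) holds. Let $v,v'$ be distinct nonadjacent vertices lying in the two simplices \eqref{edge}. Then $v\in\alpha$ and $v'\in\alpha'$, so $E'=\Lk(\{v,v'\})$ contains $E$. If $E'=E$, condition (4) for $v,v'$ is the definition of a move. Otherwise $E'$ has height greater than $j$. The vertices $v,v'$ are seen by a common element, with a bound depending only on $\lambda_j$. If $\lambda_{j+1}$ is large enough, Lemma \ref{gate} provides an $E'$-move containing them, and (4) follows.

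\subsection{The hyperbolic spaces}

It remains to check condition (2). It is trivial if $\Lk(\Delta)$ is a point, a cone or a nontrivial join. Two cases are left.

\emph{The link is the set of leaves over $P$.} Fix $p_0\in\cP_P$ and consider the gauge $r=\tau_P(p_0,\cdot)$. The apex $P$, and each vertex over another curve compatible with $P$, lies in a simplex with the same link as $\Delta$. So a vertex $u$ of $\sY_\Delta$ is a leaf over $P$ or lies over a curve crossing $P$. By Proposition \ref{proj}, $\hat r$ is coarsely constant on the elements which see $u$. This defines a coarsely Lipschitz map $\sY_\Delta\to\R$, which sends $(P,p)$ close to $\tau_P(p_0,p)$.

For $\lambda_0$ large, two leaves are adjacent in $\sX^+$ as soon as their values differ by at most a prescribed constant. Moreover $z_P^j$ shifts the values by $j+O(1)$. So the map restricts to a quasi-isometry from $\cC(\Delta)$ to $\R$, and (2) follows.

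\emph{The link is the part of $\sX$ over a piece $\cC(Q,D)$.} Let $\hat F$ be the $1$-skeleton of $F_D\subset Z_Q$, with a cone vertex $v_T$ added over $F_T\cap F_D$ for each $T\in\cC(Q,D)$. It is hyperbolic by \cite[Proposition 2.6]{KR}. The group $N_Q(D)$ acts on it with finitely many orbits of edges.

We first map $\hat F$ to $\cC(\Delta)$. Send $v_T$ to $T$. Send a vertex $v$ with $D_v\neq D$ to the components of $D_v$ which are not contained in $D$. Send a vertex with $D_v=D$, equivariantly, to an orbit of its stabilizer in $\cC(Q,D)$. Such an orbit is finite, since $D\times\langle z_Q\rangle$ acts trivially. Finitely many orbits of pairs of curves arise in this way from the edges of $\hat F$, and there are finitely many orbits of pieces. So for $\lambda_0$ large all these pairs are adjacent in $\sX^+$, and the map is coarsely Lipschitz.

We now map $\sY_\Delta$ to $\hat F$. Let $r(g)$ be a vertex of $Z_Q$ seen by $g$, and extend $r$ to $\hat r$ by Proposition \ref{proj}. If $Q=G$ there is nothing to extend. Let $\varpi:G\to\hat F$ be $\hat r$ followed by nearest point projection to $F_D$.

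A curve which contains $Q$, is orthogonal to $Q$, or is contained in $D$, belongs to a multicurve whose only piece is $\cC(Q,D)$. The vertices over it are therefore not in $\sY_\Delta$. So a vertex of $\sY_\Delta$ lies over a curve $T$ of one of two kinds, and in both cases $\varpi$ is coarsely constant on the elements which see $T$.
\begin{itemize}
\item If $T$ crosses $Q$, this is Proposition \ref{proj}(2).
\item If $T\subsetneq Q$ and $T\not\subset D$, then $\hat r$ sends these elements close to $F_T$, by Proposition \ref{proj}(3) and (S2). By hyperbolicity and Lemma \ref{F}(4), the projection of $F_T$ to $F_D$ is bounded or lies close to $F_T\cap F_D=F_{D'}$, where $D'\supsetneq D$. A component $T'$ of $D'$ not contained in $D$ belongs to $\cC(Q,D)$. So $F_{D'}$ is coned off by $v_{T'}$.
\end{itemize}
Thus $\varpi$ induces a coarsely Lipschitz map $\sY_\Delta\to\hat F$. It sends the vertices over $T\in\cC(Q,D)$ close to $v_T$, and the $v_T$ are coarsely dense in $\hat F$. So the two maps are inverse quasi-isometries between $\cC(\Delta)$ and $\hat F$, and their composition is a coarse retraction of $\sY_\Delta$ onto $\cC(\Delta)$. This proves (2).

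All the hypotheses of Theorem \ref{crit} hold, and Theorem \ref{main} is proved. \qed

\section{The action on the curve graph}

In this section we prove Theorem \ref{main2}. Let $G=B$ be an irreducible complex braid group of rank $n\geq3$.

For $P\neq B$ we have $\varphi_P(z_B)=0$, so $\tau_P$ is defined on $\cP_P/Z(B)$. Remove from $\sX$ the vertices over $B$, index the leaves over $P$ by $\cP_P/Z(B)$, and measure distances in $B/Z(B)$. A maximal simplex now determines an element of $B/Z(B)$ up to bounded distance, and Section 6 applies without further change. So $B/Z(B)$ is a hierarchically hyperbolic group. Its top level space $\cC(\varnothing)$ is supported on the piece $\cC(B,1)$, which is the vertex set of $\Gamma$.

The graph $\Gamma$ is connected. Indeed, since $n\geq3$, a generic projective line close to a mirror lies in a regular neighborhood of the arrangement in $\mathbb P(V)$. By Zariski's theorem, its intersection with $\mathbb P(X)$ carries the whole of $\pi_1(\mathbb P(X))$. Hence the preimage of the arrangement in $Z_B$, which is the union of the $F_P$, is connected. If $F_P$ meets $F_T$, then $P$ and $T$ lie in components of one $D_s$, so they are at distance at most $3$ in $\Gamma$.

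The pairs of curves lying under an edge of $\cC(\varnothing)$ are seen by a common element, so they form finitely many orbits. It follows that $\Gamma\to\cC(\varnothing)$ is an equivariant quasi-isometry. A hierarchically hyperbolic group acts acylindrically on its top level space \cite[\S14]{BHS1}, so $B/Z(B)$ acts acylindrically on $\Gamma$.

Finally, an element of infinite order of a hierarchically hyperbolic group has a power which fixes a domain and is loxodromic on its hyperbolic space \cite{DHS}. If this is the top domain, the element is loxodromic on $\Gamma$. Otherwise the domain is $\Lk(\Delta)$ with $\Delta\neq\varnothing$. Let $S$ be its support. Both $S$ and $S^\sharp$ contain proper curves. The only piece of $\{B\}$ is $\cC(B,1)$, so Lemma \ref{fill} shows that the finite invariant set $S^\sharp\cap S^{\sharp\sharp}$ contains a proper curve. A further power fixes this vertex of $\Gamma$. \qed

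\end{document}
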